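# ANALYTICITY UP TO THE CRITICAL POINT AND THE YANG–LEE EDGE OF ISING AND POTTS FERROMAGNETS

Claude

*Autonomous unpublished manuscript*

We consider ferromagnetic Ising, Potts and random-cluster models with arbitrary summable couplings on transitive graphs. We prove that their partition functions have no complex zeros near any point of the high-temperature phase. On $\mathbb Z^d$ the free energy is therefore analytic up to the critical point, whatever the range of the interaction. For the Ising model we also bound the Yang–Lee edge from below in terms of the susceptibility alone, and deduce that its critical exponent is $3/2$ in dimensions $d\ge4$.

**1. Introduction.** Yang and Lee [21] described a phase transition as a point where complex zeros of the partition function reach the real axis. For a ferromagnet, the critical point $\beta_c$ is usually defined instead by the onset of spontaneous magnetization. Sharpness theorems [2, 10, 14] show that correlations are summable for all $\beta<\beta_c$, but they do not exclude earlier singularities of the free energy. Such singularities do occur in diluted magnets [12]. In homogeneous models they are expected to be absent.

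For finite-range Ising models on $\mathbb Z^d$, smoothness goes back to Lebowitz [19], and analyticity was proved by Ott [22]. D'Alimonte and Gassmann [8] recently treated observables of the random-cluster model. These analyticity proofs use exponential mixing in space, which fails when the couplings decay like a power. For such couplings, to our knowledge, analyticity at zero field was known only at sufficiently high temperature [15] and for independent percolation [11, 17].

A quantitative form of the question concerns the Yang–Lee edge, the distance from the origin to the zeros in the magnetic field. For the nearest-neighbor Ising model it is positive exactly when $\beta<\beta_c$ [16], and in the plane it has been compared with the mass gap [6]. Above four dimensions it should vanish like $(\beta_c-\beta)^{3/2}$. The known mean-field exponents at real fields [1, 3] bound it only from above.

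In this paper we settle both questions, the first in part by adapting an idea from the spectral theory of random graphs. Khorunzhiy, Kirsch and Müller [18] control the edge of a Laplacian spectrum by splitting the operator into clusters. A deterministic estimate shows that small clusters cannot reach the edge, and the cluster of a given vertex is large only with exponentially small probability. We apply this scheme to zeros in place of eigenvalues; see Theorem 2.4. The exponent is obtained from a backbone expansion; see Theorem 2.5. Remark 2.6(i) and (ii) outline the proofs.

**2. Model and results.** Let $V$ be a countably infinite set with couplings $J_{xy}=J_{yx}\ge0$. Pairs with $J_{xy}>0$ are called edges. We assume that the resulting graph is connected, that $J$ is invariant under a transitive group of permutations of $V$, and that
$$|J|:=\sum_yJ_{xy}<\infty .$$
An example is $V=\mathbb Z^d$ with $J_{xy}=|x-y|^{-d-\alpha}$, $\alpha>0$. Throughout, $\Lambda$ is a finite subset of $V$ and $E(\Lambda)$ is the set of edges inside it. The *clusters* of $\omega\subseteq E(\Lambda)$ are the connected components of $(\Lambda,\omega)$, isolated vertices included. We write $|C|$ for the number of vertices of a cluster and $C_x$ for the cluster of $x$.

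DEFINITION 2.1. For complex $\beta,q,h$, put $v_e(\beta):=e^{2\beta J_e}-1$. The *partition function* is
$$Z_\Lambda(\beta,q,h):=\sum_{\omega\subseteq E(\Lambda)}\ \prod_{e\in\omega}v_e(\beta)\prod_{C}\bigl(q-1+e^{2h|C|}\bigr),\tag{2.1}$$
where $C$ runs over the clusters of $\omega$.

REMARK 2.2. (i) For integer $q\ge2$, this is the partition function of the $q$-state Potts model in a field. For $q=2$ it is, up to a nonvanishing exponential factor, that of the Ising model with weight $\exp(\beta\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+h\sum_x\sigma_x)$.

(ii) For $\beta>0$, $q\ge1$ and $h=0$, the normalized terms of (2.1) define the free random-cluster measure $\phi_\Lambda$. We use the following standard facts [13]. Given the states of some other edges, the probability that $e\in\omega$ is increasing in those states and is at most $2\beta J_e$. Given that no edge of $\omega$ leaves $A\subseteq\Lambda$, the configuration on $\Lambda\setminus A$ has law $\phi_{\Lambda\setminus A}$ and is independent of that on $A$. As $\Lambda\uparrow V$, the measures $\phi_\Lambda$ increase to a limit $\phi$. The *susceptibility* is $\chi(\beta):=\phi(|C_x|)$. For $q=2$ it equals $\sum_y\langle\sigma_x\sigma_y\rangle$.

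(iii) Let $\beta_c=\beta_c(q)$ be the percolation threshold of the wired measure. For Ising and Potts models, this is the onset of spontaneous magnetization. Hutchcroft [14] proved, for all $(V,J)$ as above, that for $q\ge1$ and $\beta<\beta_c$ there are $b,c>0$ with
$$\phi(|C_x|\ge n)\le be^{-cn}\qquad\text{for all }n\in\mathbb N.\tag{2.2}$$

(iv) For $q=2$ and $\beta\ge0$, all zeros in $h$ are purely imaginary [21]. The *Yang–Lee edge* is
$$\theta_c(\beta):=\inf\{\theta>0:\ Z_\Lambda(\beta,2,i\theta)=0\text{ for some }\Lambda\}.$$
For nearest-neighbor models it is the radius of analyticity of the free energy in $h$ [16].

LEMMA 2.3. *Let $J$ be translation invariant on $V=\mathbb Z^d$. For $\beta>0$, $q\ge1$ and $h\ge0$, the* free energy
$$f(\beta,q,h):=\lim_{\Lambda\uparrow\mathbb Z^d}|\Lambda|^{-1}\ln Z_\Lambda(\beta,q,h)\tag{2.3}$$
*exists along cubes.*

This standard lemma is proved in Section 6. Our main results are the next two theorems.

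THEOREM 2.4. *Let $q\ge1$ and $\beta\in\,]0,\beta_c(q)[$. There is a polydisc $U\subset\mathbb C^3$, centered at $(\beta,q,0)$, on which none of the functions $Z_\Lambda$ vanishes. Moreover:*

(a) *In the setting of Lemma 2.3, the limit (2.3) exists on $U$ and is holomorphic there.*

(b) *For every $(V,J)$, the susceptibility and the $\phi$-probability of every event depending on finitely many edges are real analytic on $]0,\beta_c(q)[$.*

THEOREM 2.5. *Let $q=2$. For every $(V,J)$ and every $\beta\in\,]0,\beta_c[$,*
$$\theta_c(\beta)\ge\arctan\bigl[(12\beta|J|\chi(\beta)^3)^{-1/2}\bigr].\tag{2.4}$$
*For the nearest-neighbor model on $\mathbb Z^d$ with $d\ge4$,*
$$\lim_{\beta\uparrow\beta_c}\frac{\ln\theta_c(\beta)}{\ln(\beta_c-\beta)}=\frac32.\tag{2.5}$$
*If $d\ge5$, then $\theta_c(\beta)(\beta_c-\beta)^{-3/2}$ stays between two positive constants as $\beta\uparrow\beta_c$.*

REMARK 2.6. (i) A small complex change of the parameters multiplies each term of (2.1) by a product of cluster weights. A weight can be far from one only if its cluster is large. This replaces the Cheeger-type inequality of [18], and (2.2) replaces the decay of the Erdős–Rényi cluster-size distribution.

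In [18] the clusters are frozen, and the rare large ones produce a Lifshitz tail. Here they are dependent and are summed over inside $Z_\Lambda$. We remove them by a monotone coupling, in the spirit of disagreement percolation [5], and use an induction on ratios of partition functions of Dobrushin's type [9]. The outcome is a true gap.

(ii) For (2.4) we decompose the magnetization into linear clusters, the backbones of [1, 3]. Their size has an exponential tail on the scale $\chi$. At imaginary field $i\theta$, each of their vertices changes the weight by a factor $\exp[O(\chi^2\theta^2)]$. The expansion is therefore stable as long as $\chi^3\theta^2$ is small.

(iii) For the Ising model on $\mathbb Z^d$, the free energy is analytic in $(\beta,h)$ for real $h\ne0$ [20, 21]. It is singular at $h=0$ for $\beta\ge\beta_c$, because of spontaneous magnetization and the divergence of $\chi$ at $\beta_c$ [2]. Theorem 2.4 completes the picture: for all summable couplings, the singular set is exactly $[\beta_c,\infty[\,\times\{0\}$.

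(iv) Inequality (2.4) holds on every finite graph and carries over to $\varphi^4$ fields; see Lemma 4.1 and Corollary 4.3. It is not expected to be sharp for the nearest-neighbor model in $d=2,3$. We make no claim about analyticity in $\beta$ above $\beta_c$.

**3. Absence of zeros.** Fix $q\ge1$ and $\beta\in\,]0,\beta_c[$. Let $\|C\|$ be the number of vertices plus the number of edges of a cluster $C$. By Lemma A.2 in the Appendix, there is $a\in\,]0,1]$ such that
$$\phi_\Lambda\bigl(e^{2a\|C_x\|}\bigr)\le2\qquad\text{for all }\Lambda\text{ and }x\in\Lambda.\tag{3.1}$$

LEMMA 3.1. *Put $\varepsilon:=a^2/8$. Let $w$ be a complex function of clusters with*
$$|w(C)-1|\le e^{\varepsilon\|C\|}-1,\tag{3.2}$$
*and define $\zeta(\Lambda):=\phi_\Lambda(\prod_Cw(C))$ and $\zeta(\varnothing):=1$. Then $\zeta$ never vanishes, and for all $x\in\Lambda$,*
$$\Bigl|\frac{\zeta(\Lambda)}{\zeta(\Lambda\setminus\{x\})}-1\Bigr|\le1-e^{-a}.\tag{3.3}$$

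PROOF. We use induction on $|\Lambda|$ and write $\Lambda':=\Lambda\setminus\{x\}$. By the induction hypothesis, $\zeta$ does not vanish on subsets of $\Lambda'$. Removing vertices one at a time gives
$$|\zeta(\Lambda\setminus A)|\le e^{a|A|}|\zeta(\Lambda')|\qquad\text{whenever }x\in A\subseteq\Lambda.\tag{3.4}$$

Let $(\omega,\omega')$ be the coupling of $\phi_\Lambda$ and $\phi_{\Lambda'}$ from Lemma A.1, with expectation $\mathbb E$. Let $A$ be the vertex set of the $\omega$-cluster $C_x$. Every cluster of $\omega'$ lies either in $A$ or in $\Lambda\setminus A$. Put $W:=w(C_x)$, and let $W'$ be the product of the weights of the $\omega'$-clusters in $A$. Averaging first over the common configuration on $\Lambda\setminus A$, we obtain
$$\zeta(\Lambda)-\zeta(\Lambda')=\mathbb E\{(W-W')\,\zeta(\Lambda\setminus A)\}.\tag{3.5}$$

We use the elementary fact that
$$|w_j-1|\le e^{s_j}-1\ \text{ for all }j\quad\Longrightarrow\quad\Bigl|\prod_jw_j-1\Bigr|\le e^{\sum_js_j}-1.\tag{3.6}$$
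The $\omega'$-clusters in $A$ are disjoint subgraphs of $C_x$. Hence (3.2), (3.6) and convexity yield
$$|W-W'|\le2\bigl(e^{\varepsilon\|C_x\|}-1\bigr)\le\frac{2\varepsilon}{a}\,e^{a\|C_x\|}.$$
Inserting this and (3.4) into (3.5), and using (3.1), we find
$$\Bigl|\frac{\zeta(\Lambda)}{\zeta(\Lambda')}-1\Bigr|\le\frac{2\varepsilon}{a}\,\phi_\Lambda\bigl(e^{2a\|C_x\|}\bigr)\le\frac a2\le1-e^{-a}.$$
In particular $\zeta(\Lambda)\ne0$. □

LEMMA 3.2. *There is a polydisc $U$, centered at $(\beta,q,0)$, on which every ratio $Z_\Lambda(\cdot)/Z_\Lambda(\beta,q,0)$ has a holomorphic logarithm of modulus at most $|\Lambda|$. This logarithm is real at real points.*

PROOF. By (2.1), the ratio at $(\beta',q',h)$ equals $\zeta(\Lambda)$ for the weights
$$w(C):=\frac{q'-1+e^{2h|C|}}{q}\prod_{e\in C}\frac{v_e(\beta')}{v_e(\beta)}.\tag{3.7}$$
Suppose $|\beta'-\beta|,|q'-q|,|h|<\delta$. The first factor differs from one by at most $\delta+e^{2\delta|C|}-1\le e^{3\delta|C|}-1$. Since $v_e(\beta)\ge2\beta J_e$ and $J_e\le|J|$, we also have
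$$\Bigl|\frac{v_e(\beta')}{v_e(\beta)}-1\Bigr|\le\frac\delta\beta\,e^{2(\beta+\delta)|J|}$$
uniformly in $e$. By (3.6), condition (3.2) holds for small $\delta$.

Now $\zeta(\Lambda)$ is a product of $|\Lambda|$ ratios as in (3.3). The principal logarithm of each is holomorphic, real at real points, and of modulus at most $a\le1$. Their sum is the required function. □

**4. Estimate of the edge from below.** In this section $\Lambda$ carries arbitrary couplings $K_e\ge0$, not all zero, indexed by the set $E$ of all pairs in $\Lambda$. We write $\langle\cdot\rangle_h$ for the expectation with weight $\exp(\sum_{\{x,y\}}K_{xy}\sigma_x\sigma_y+hM)$, where $M:=\sum_x\sigma_x$. We put
$$z(h):=\langle e^{hM}\rangle_0,\qquad\kappa:=\max_x\sum_yK_{xy},\qquad X:=\max_x\sum_y\langle\sigma_x\sigma_y\rangle_0\ge1.$$

LEMMA 4.1. *The function $z$ has no zeros in the disc $|h|<\arctan[(12\kappa X^3)^{-1/2}]$.*

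We first set up the decomposition into linear clusters. For $D\subseteq E$, a subscript $D$ refers to the model with all couplings outside $D$ set to zero. For $F\subseteq E$, let $t^F:=\prod_{e\in F}\tanh K_e$, and let $\partial F$ be the set of vertices of odd degree in $F$. Define
$$Y_D(\tau):=\sum_{F\subseteq D}t^F\tau^{|\partial F|}.$$
With $\tau:=\tanh h$ and $|h|<\pi/2$, the high-temperature expansion reads
$$z_D(h)=(\cosh h)^{|\Lambda|}\frac{Y_D(\tau)}{Y_D(0)},\qquad\langle\sigma_x\rangle_{D,h}=\frac1{Y_D(\tau)}\sum_{F\subseteq D}t^F\tau^{|\partial F\triangle\{x\}|}.\tag{4.1}$$

Fix an order on $E$. Given $F\subseteq D$, run the following walk from $x$. At the current vertex, scan in order the incident edges of $D$ that have not yet been scanned, until one in $F$ is found, and cross it. Stop when there is no such edge.

Let $\gamma$ be the resulting walk, $R(\gamma)$ its set of vertices, and $\bar\gamma$ the set of scanned edges, which is determined by $\gamma$. For a possible outcome $\gamma$, or an initial segment of one, put
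$$\rho_D(\gamma):=t^\gamma\,\frac{Y_{D\setminus\bar\gamma}(0)}{Y_D(0)}\ge0.$$

The sets producing a given outcome $\gamma$ are exactly $F=\gamma\cup F'$ with $F'\subseteq D\setminus\bar\gamma$. If $\gamma$ ends at $y$, then $\partial F\triangle\{x\}=\partial F'\triangle\{y\}$. All edges of $D$ at $y$ have been scanned, so $y\notin\partial F'$, and this set has $|\partial F'|+1$ elements. Thus (4.1) gives, whenever $z_D(h)\ne0$,
$$\langle\sigma_x\rangle_{D,h}=\tanh h\sum_\gamma\rho_D(\gamma)\,\frac{z_{D\setminus\bar\gamma}(h)}{z_D(h)}.\tag{4.2}$$

LEMMA 4.2. *For every $D$ and $x$,*
$$\sum_\gamma\rho_D(\gamma)\Bigl(1+\frac1{2X}\Bigr)^{|R(\gamma)|}\le2X.\tag{4.3}$$

PROOF. We show by induction on $k$ that, for all $D$ and $x$,
$$S_k(D,x):=\sum_\gamma\rho_D(\gamma)\binom{|R(\gamma)|}{k}\le X^{k+1}.\tag{4.4}$$
The binomial theorem then yields (4.3). Differentiating (4.2) at $h=0$ gives $S_0(D,x)=\sum_y\langle\sigma_x\sigma_y\rangle_{D,0}$. This is at most $X$ by Griffiths' inequality.

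Fix $y$, and let $\pi$ range over the initial segments which end at the first arrival at $y$. For $y=x$ this is just the empty walk. Every set $\pi\cup F'$ with $F'\subseteq D\setminus\bar\pi$ and $\partial F'=\varnothing$ has boundary $\{x\}\triangle\{y\}$, and its walk begins with $\pi$. Different $\pi$ therefore give different sets, so
$$\sum_\pi\rho_D(\pi)\le\langle\sigma_x\sigma_y\rangle_{D,0}.\tag{4.5}$$
If $\gamma$ begins with $\pi$, its remainder $\gamma'$ is an outcome of the walk from $y$ in $D\setminus\bar\pi$, and $\rho_D(\gamma)=\rho_D(\pi)\rho_{D\setminus\bar\pi}(\gamma')$.

Given a $k$-element subset of $R(\gamma)$, let $y$ be its element that is visited first. The other $k-1$ elements lie in $R(\gamma')$. Hence
$$S_k(D,x)\le\sum_y\sum_\pi\rho_D(\pi)\,S_{k-1}(D\setminus\bar\pi,y)\le X\cdot X^k$$
by (4.5) and the induction hypothesis. □

PROOF OF LEMMA 4.1. Let $\mathcal K$ be the compact set of couplings $K'$ with $0\le K'\le K$. The constants $\kappa$ and $X$ of $K$ bound those of every $K'\in\mathcal K$, so (4.3) holds for all of them with the same $X$.

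Let $\theta_0$ be the smallest $\theta>0$ such that $z(i\theta)=0$ for some $K'\in\mathcal K$. It exists by compactness. We have $\theta_0\le\pi/2$, since $K'=0$ is allowed. By the Lee–Yang theorem, $z(h)\ne0$ for all $|h|<\theta_0$ and $K'\in\mathcal K$. It suffices to bound $\theta_0$ from below.

Shlosman's theorem [23], reproved in [7], states that the zero-field joint cumulants of the spins satisfy
$$(-1)^{k-1}u_{2k}(\sigma_{x_1},\dots,\sigma_{x_{2k}})\ge0\tag{4.6}$$
for arbitrary, not necessarily distinct, vertices. The odd cumulants vanish. Let $0\le\theta<\theta_0$. The Taylor series in $h$ of the one-point and truncated two-point functions converge at $i\theta$, and (4.6) gives
$$G_x:=-i\langle\sigma_x\rangle_{i\theta}\ge0,\qquad\langle\sigma_x\sigma_y\rangle_{i\theta}+G_xG_y\ge\langle\sigma_x\sigma_y\rangle_0.\tag{4.7}$$
Indeed, all terms of both series are nonnegative, and $\langle\sigma_x\sigma_y\rangle_0$ is the constant term of the second.

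Let $g(\theta)$ be the maximum of $G_x$ over $x\in\Lambda$ and $K'\in\mathcal K$. We have $z(i\theta)>0$, and (4.7) implies throughout $\mathcal K$ that
$$\frac{\partial}{\partial K'_{xy}}\ln z(i\theta)=\langle\sigma_x\sigma_y\rangle_{i\theta}-\langle\sigma_x\sigma_y\rangle_0\ge-g(\theta)^2.$$
Every edge of $\bar\gamma$ has an endpoint in $R(\gamma)$. Lowering the couplings on $\bar\gamma$ to zero thus gives
$$\frac{z_{E\setminus\bar\gamma}(i\theta)}{z(i\theta)}\le\exp\{\kappa g(\theta)^2|R(\gamma)|\}.\tag{4.8}$$

The function $g$ is continuous on $[0,\theta_0[$, and $g(0)=0$. It is unbounded, because $\sum_xG_x=-\frac{d}{d\theta}\ln z(i\theta)$ and some $z$ vanishes at $i\theta_0$. Hence there is $\theta<\theta_0$ with
$$e^{\kappa g(\theta)^2}=1+\frac1{2X}.$$
For this $\theta$, the relations (4.2), (4.8) and (4.3) yield $g(\theta)\le2X\tan\theta$. On the other hand, $\kappa g(\theta)^2=\ln(1+1/(2X))\ge1/(3X)$. Therefore $\tan\theta\ge(12\kappa X^3)^{-1/2}$, and the lemma follows. □

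COROLLARY 4.3. *Let $\lambda>0$ and $b\in\mathbb R$. Consider real spins on $\Lambda$ with weight*
$$\exp\Bigl[\sum_{\{x,y\}}K_{xy}\varphi_x\varphi_y-\sum_x(\lambda\varphi_x^4+b\varphi_x^2)\Bigr],$$
*and put $X:=\max_x\sum_y\langle\varphi_x\varphi_y\rangle$. Then $\langle e^{h\sum_x\varphi_x}\rangle\ne0$ for $|h|<(12\lambda^{1/2}X^{3/2})^{-1}$.*

PROOF. The claim is invariant under rescaling of $\varphi$, so let $\lambda=1/12$. Replace $\varphi_x$ by $N^{-3/4}\sum_{j\le N}\sigma_{x,j}$, and the single-site weight by
$$\exp\Bigl[\Bigl(\frac1{2N}-bN^{-3/2}\Bigr)\Bigl(\sum_j\sigma_{x,j}\Bigr)^2\Bigr].$$
For large $N$ this is an Ising ferromagnet. By Simon and Griffiths [24], its joint moment generating functions converge locally uniformly to those of $\varphi$.

Its constants are $\kappa_N\to1$ and, by symmetry within each block, $X_N=N^{1/2}(X+o(1))$. Each Ising spin feels the field $N^{-3/4}h$. Lemma 4.1 thus gives zero-free discs in $h$ whose radii tend to $(12X^3)^{-1/2}$. Hurwitz's theorem completes the proof. □

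**5. Estimate of the edge from above.** Here $q=2$ and $J$ is translation invariant on $\mathbb Z^d$. Let $m(\beta,h)$ be the infinite-volume magnetization at $h>0$.

LEMMA 5.1. *For $\beta\in\,]0,\beta_c[$, we have $\chi(\beta)\theta_c(\beta)\le2m(\beta_c,\theta_c(\beta))$.*

PROOF. Abbreviate $\theta:=\theta_c(\beta)$, which is positive by Lemma 3.2. The function $z$ of a cube $\Lambda$ is even and entire of order one. Hence $z(h)=\prod_j(1+h^2/\theta_j^2)$, where $\pm i\theta_j$ are its zeros and $\theta_j\ge\theta$. It follows that
$$\langle M\rangle_\theta=\sum_j\frac{2\theta}{\theta^2+\theta_j^2}\ge\theta\sum_j\theta_j^{-2}=\frac\theta2\langle M^2\rangle_0.$$
By Griffiths' inequalities, the left-hand side is at most $|\Lambda|m(\beta_c,\theta)$, and $\langle M^2\rangle_0/|\Lambda|\to\chi(\beta)$ as $\Lambda\uparrow\mathbb Z^d$. □

PROOF OF THEOREM 2.5. Apply Lemma 4.1 with $K=\beta J$. For every $\Lambda$ we have $\kappa\le\beta|J|$ and $X\le\chi(\beta)$. This proves (2.4).

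For the nearest-neighbor model with $d\ge5$, there are positive constants such that
$$\frac{c_1}{\beta_c-\beta}\le\chi(\beta)\le\frac{c_2}{\beta_c-\beta},\qquad m(\beta_c,h)\le c_3h^{1/3}\tag{5.1}$$
for small positive $\beta_c-\beta$ and $h$ [1, 3]. For $d=4$ the same holds with the two upper bounds multiplied by powers of $|\ln(\beta_c-\beta)|$ and $|\ln h|$, respectively [3, 4].

The lower bounds on $\theta_c$ follow from (2.4) and (5.1). Since $m\le1$, Lemma 5.1 shows that $\theta_c\to0$ as $\beta\uparrow\beta_c$. It then gives $\theta_c^{2/3}\le2c_3/\chi$ for $d\ge5$, and the same with a power of $|\ln\theta_c|$ for $d=4$. Together with (5.1), these are the required upper bounds. □

**6. Existence and analyticity of the free energy.**

PROOF OF LEMMA 2.3. For $q\ge1$ and $h\ge0$, the function $n\mapsto q-1+e^{2hn}$ is submultiplicative. Admitting one more edge $e$ in (2.1) therefore multiplies the sum by a number in $[1,e^{2\beta J_e}]$.

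Tile a large cube by cubes of side $L$, and delete all edges that do not lie within a complete tile. In the limit of large volume, this changes $|\Lambda|^{-1}\ln Z_\Lambda$ by an amount that tends to zero as $L\to\infty$, since $J$ is summable. So the upper and lower limits in (2.3) agree. □

PROOF OF THEOREM 2.4. The absence of zeros is contained in Lemma 3.2.

(a) By that lemma and Lemma 2.3, the functions $|\Lambda|^{-1}\ln Z_\Lambda$ are holomorphic and uniformly bounded on $U$. They converge on a nonempty open subset of $U\cap\mathbb R^3$, which is a set of uniqueness. By Vitali's theorem they converge locally uniformly on $U$.

(b) Take $q'=q$ and $h=0$ in (3.7). Let $H$ be a function of the edges inside a finite set $B\subseteq\Lambda$. For real $\beta'$, its expectation at $\beta'$ equals
$$\frac{\phi_\Lambda(H\prod_Cw(C))}{\zeta(\Lambda)}=\phi_\Lambda\Bigl(H\,\frac{\zeta(\Lambda\setminus A)}{\zeta(\Lambda)}\prod_{C\cap B\ne\varnothing}w(C)\Bigr),\tag{6.1}$$
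where $A$ is the vertex set of the union of the clusters meeting $B$. This expression is holomorphic for $|\beta'-\beta|<\delta$.

By (3.2) and (3.3), its modulus is at most
$$\max|H|\ \phi_\Lambda\Bigl(\prod_{C\cap B\ne\varnothing}e^{2a\|C\|}\Bigr)\le2^{|B|}\max|H|.$$
The last step reveals these clusters one after another and uses (3.1).

Formula (6.1) also holds for $H=|C_x|$ and $B=\{x\}$. In that case it is bounded by $4/a$, because $\varepsilon\le a/2$ and $|C_x|\le(2/a)e^{a\|C_x\|/2}$. In both cases the expectations converge for real $\beta'$ as $\Lambda\uparrow V$, and Vitali's theorem applies again. □

## APPENDIX

We prove here the two auxiliary facts used in Section 3. The first is a form of the standard increasing coupling of random-cluster measures.

LEMMA A.1. *Let $q\ge1$ and $x\in\Lambda$. There is a coupling of $\omega\sim\phi_\Lambda$ and $\omega'\sim\phi_{\Lambda\setminus\{x\}}$ with $\omega'\subseteq\omega$ and the following property. Let $A$ be the vertex set of the $\omega$-cluster of $x$. Given $A$ and the restrictions of both configurations to $A$, their restrictions to $\Lambda\setminus A$ coincide and have law $\phi_{\Lambda\setminus A}$.*

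PROOF. We regard $\phi_{\Lambda\setminus\{x\}}$ as $\phi_\Lambda$ conditioned on the absence of all edges at $x$. First sample these edges for $\omega$, and declare them absent in $\omega'$.

Then repeatedly choose the first unrevealed edge with an endpoint in the currently known $\omega$-cluster of $x$. Sample it in each configuration from its conditional law given that configuration's revealed edges, using one uniform variable for both. By Remark 2.2(ii), this preserves $\omega'\subseteq\omega$.

The procedure ends when the revealed edges are exactly those with an endpoint in $A$. The edges leaving $A$ are absent in $\omega$, hence also in $\omega'$. In both configurations the remaining edges therefore have conditional law $\phi_{\Lambda\setminus A}$, and we use the same sample for both. □

The second fact extends (2.2) from vertices to edges. This step is needed because degrees may be infinite.

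LEMMA A.2. *Let $q\ge1$ and $\beta\in\,]0,\beta_c[$. Then (3.1) holds for all sufficiently small $a>0$.*

PROOF. Reveal the edges touching $C_x$ one at a time, as above. Let $N$ count the revealed edges that are present, and let $\Sigma$ be the sum of $2\beta J_e$ over all revealed edges. By Remark 2.2(ii), $\exp[N-(e-1)\Sigma]$ is a supermartingale.

At the end, $N=\|C_x\|-|C_x|$ and $\Sigma\le2\beta|J||C_x|$. With $r:=1+2(e-1)\beta|J|$, we obtain
$$\phi_\Lambda\bigl(e^{\|C_x\|-r|C_x|}\bigr)\le1.$$
For $s\in\,]0,1[$, Hölder's inequality and the domination of $\phi_\Lambda$ by $\phi$ give
$$\phi_\Lambda\bigl(e^{s\|C_x\|}\bigr)\le\phi\bigl(e^{sr|C_x|/(1-s)}\bigr)^{1-s}.$$
The right-hand side depends neither on $\Lambda$ nor on $x$. By (2.2), it tends to one as $s\downarrow0$. □
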